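\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\HH}{\mathcal H}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ddb}{\partial\bar\partial}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\begin{center}
{\Large\bf Cusp forms of small slope,\\ orthogonal modular varieties and hyperbolicity}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace*{1cm}

\noindent
We construct cusp forms of slope at most $4\pi+\varepsilon$ for every lattice of signature $(2,n)$. We use them to show that an arithmetic group without reflections has a quotient of general type if $n\geq 9$. We also find the optimal uniform level in the theorems of Nadel and Brunebarbe for these groups. For every even lattice and every $N\geq 7$ the Baily-Borel compactification at level $N$ is Kobayashi hyperbolic and all its subvarieties are of general type. This fails for $N=6$.

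\section{Introduction}

Tai \cite{AMRT} and Mumford \cite{Mu} proved that the quotient of a bounded symmetric domain by a sufficiently small arithmetic group is of general type. For small enough groups Nadel \cite{N} showed that the nonconstant entire curves in the compactification lie in the boundary, and Brunebarbe \cite{B1} that all subvarieties of the quotient are of general type (see also \cite{B2,R}). The problem is to say how small the group has to be. Explicit levels for Siegel modular varieties are given in \cite{N,HT,B1,C}. For the complex ball Bakker and Tsimerman \cite{BT} found that no level is needed for general type once the group is torsion-free with unipotent cusps and the dimension is at least $4$.

For orthogonal groups of signature $(2,n)$ the cusps are usually handled by a cusp form of weight less than $n$, as in the work of Gritsenko, Hulek and Sankaran \cite{GHS}. In this way Ma \cite{Ma} proved general type for all lattices with $n\geq 109$, and up to scaling for all but finitely many with $n\geq 21$ or $n=17$. M\"uller and Scheithauer \cite{MS} recently treated the lattice $II_{2,26}$. These results allow reflections. We know of no earlier optimal level for orthogonal groups, nor of an explicit one that is independent of $n$.

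Here we show that the obstruction coming from the cusps is bounded by an absolute constant. This has three consequences. The first is that for $n\geq 9$ every arithmetic group without reflections, and in particular every torsion-free one, has a quotient of general type. The statement is false for $n=6$, and we do not decide the cases $n=7,8$. The second is that a projective manifold of dimension at least $9$ is of general type if the complement of a normal crossing divisor carries a variation of Hodge structure of K3 type with maximal variation and unipotent local monodromy. The third is that the theorems of Nadel and Brunebarbe hold from level $7$ on for all even lattices in all dimensions. This level is optimal.

The paper is organized as follows.

Section 2 contains the notation for the cusps and an inequality for theta series.

In section 3 we add up Kudla's Green functions over a lattice and its dual. The sum behaves like the logarithm of a Borcherds product of weight $2$ with Gaussian exponents. From it we obtain the cusp forms.

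Section 4 proves the two results on general type, Theorems \ref{free} and \ref{vhs}.

In section 5 we prove the result on level structures, Theorem \ref{level}.

\section{Cusps and theta series}

We first describe the cusps of an orthogonal modular variety and attach an index to each unipotent translation. Then we bound the theta series of a definite lattice and its dual from below.

\subsection{Cusps}

Let $L$ be an integral lattice of signature $(2,n)$ with $n\geq 1$, and let $L'$ be its dual. We write $x^2=(x,x)$. Let $\HH$ be one of the two components of
\[ \{[Z]\in {\mathbb P}(L\otimes\CC) \mid Z^2=0,\ (Z,\bar Z)>0\} \]
and let $O(L)^+$ be the group of isometries of $L$ preserving $\HH$. Every arithmetic subgroup of $O(L\otimes\QQ)^+$ has finite index in a group of this form.

A modular form of weight $w$ for a subgroup $\Gamma$ of finite index is a $\Gamma$-invariant holomorphic function $F$ on the cone over $\HH$ which is homogeneous of degree $-w$. Its norm is given by $\|F\|^2=|F(Z)|^2(Z,\bar Z)^w$. We write $\ddb$ for the Levi form, taken in the sense of currents. The invariant K\"ahler metric on $\HH$ is $\omega=-\ddb\log(Z,\bar Z)$. Hence a nonzero $F$ satisfies
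\begin{equation}\label{PL}
\ddb\log\|F\|^2\geq -w\,\omega .
\end{equation}
Forms of weight $n$ and character $\det$ are sections of the canonical bundle.

Let $e$ and $f$ be rational isotropic vectors with $(e,f)=1$. We write the points of $\HH$ as $Z=f+z-\frac12z^2e$ with $z$ orthogonal to $e$ and $f$. Then $\HH$ becomes the tube on which $y=\operatorname{Im}z$ lies in a cone $C$, and $(Z,\bar Z)=2y^2$. For a rational vector $v\neq0$ in the closure of $C$ the isometry
\[ T(x)=x+(x,e)v-(x,v)e-\tfrac12v^2(x,e)e \]
acts as $z\mapsto z+v$. We call $T$ a \emph{translation}. It has type II if $v^2=0$ and type III if $v^2>0$. If $F$ has the Fourier expansion $\sum a(l)e^{2\pi i(l,z)}$ we put
\[ \ord_TF=\inf\{(l,v)\mid a(l)\neq0\}. \]
For $T\in\Gamma$ this is the order of $F(z+\zeta v)$ in $q=e^{2\pi i\zeta}$. The orders of $F$ along the boundary divisors of a toroidal compactification are numbers of this kind. $F$ is a cusp form if all $\ord_TF$ are positive, and then $\|F\|$ is bounded. The \emph{slope} of a nonzero cusp form for $O(L)^+$ is $w/\min\ord_TF$, where $T$ runs over the translations in $O(L)^+$.

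Let $T$ be a translation in $O(L)^+$. In type II let $J$ be the isotropic plane spanned by $e$ and $v$, and let $m(T)$ be the index of $(T-1)L$ in $L\cap J$. In type III we have $(T-1)^2x=-v^2(x,e)e$, and we let $m(T)$ be the index of $(T-1)^2L$ in $L\cap\RR e$. In both cases $m(T^j)=j^2m(T)$.

\begin{lem}\label{index}
If $(T-1)L\subset NL$ then $m(T)\geq N^2$. If $L$ is even, $T$ has type III and $(T-1)L'\subset NL$, then $m(T)\geq2N^2$.
\end{lem}
\begin{proof}
The first statement follows from the definitions. For the second we scale $e$ to be primitive in $L$ and choose $x\in L'$ with $(x,e)=1$. The vector $Tx-x$ lies in $NL$ and has norm $v^2$, so $v^2\geq 2N^2$. If $(L,e)=d\ZZ$ then $m(T)=dv^2$.
\end{proof}

\subsection{Theta series}

For a lattice $K$ in a Euclidean space we put $\theta(K)=\sum_{x\in K}e^{-\pi|x|^2}$, so that $\theta(K)\geq 1$. We need a better bound in higher rank. The proof uses Laguerre polynomials in the manner of \cite{CE}.

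\begin{lem}\label{theta}
If $K$ has rank $r\geq7$ and dual $K'$, then $\sqrt{\theta(K)\theta(K')}>1.4$.
\end{lem}
\begin{proof}
Put $\alpha=r/2$. Let $\mu$ be the probability measure on $[0,\infty)$ in which each $x\in K$ contributes the mass $e^{-\pi|x|^2}/\theta(K)$ at $2\pi|x|^2$. Define $\mu'$ in the same way from $K'$. Let $L_j$ be the Laguerre polynomials of parameter $\alpha-1$. The function $L_j(2\pi|x|^2)e^{-\pi|x|^2}$ has Fourier eigenvalue $(-1)^j$. Poisson summation therefore gives $\int L_j\,d(\mu+\mu')=0$ for odd $j$.

To a polynomial $p=\sum p_jt^j$ we attach
\[ P(u)=\sum_j p_j\,\alpha(\alpha+1)\cdots(\alpha+j-1)\,u^j. \]
This sends $L_j$ to a multiple of $(u-1)^j$. Suppose that $P(u)-P(1)$ is odd in $u-1$ and that $p\geq0$ on $[0,\infty)$. Then
\[ 2P(1)=\int p\,d(\mu+\mu')\geq p(0)\Big(\frac1{\theta(K)}+\frac1{\theta(K')}\Big)
   \geq\frac{2p(0)}{\sqrt{\theta(K)\theta(K')}} . \]
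Since $1/0.71>1.4$ it is enough to find such a $p$ with $1-P(1)/p(0)\geq0.29$.

For $r\geq8$ we take $p=(t-2\alpha-5)^2(t+\alpha+4)$. Then $P''(1)=0$ and
\[ 1-\frac{P(1)}{p(0)}=\frac{\alpha(2\alpha^2+12\alpha+19)}{(2\alpha+5)^2(\alpha+4)} . \]
This exceeds $0.29$ because $0.84\alpha^3+1.56\alpha^2-11.45\alpha-29>0$ for $\alpha\geq4$.

For $r=7$ we take
\[ p=(t-12)^2(t-24)^2\big(t^3+\tfrac{11}2t^2+bt+c\big). \]
Then $P^{(6)}(1)=0$. The conditions $P^{(4)}(1)=P''(1)=0$ are equivalent to
\[ c=34.5\,b-2516.25,\qquad 684\,c+4789.5\,b=697306.5 . \]
The solution $b=85.193\ldots$, $c=422.914\ldots$ is positive, so $p\geq0$ on $[0,\infty)$. Rounded to thousands, the coefficients of $1,u,\ldots,u^7$ in $P$ are $10^3$ times
\[ 35078,\ -5962,\ -8169,\ 8483,\ -9094,\ 6593,\ -2387,\ 341 . \]
Hence $1-P(1)/p(0)=0.2906\ldots$
\end{proof}

\section{Green functions and cusp forms}

We now define an invariant function $\varphi\leq0$ on $\HH$, compute its Levi form and estimate its decay at the cusps. The $L^2$-method then turns $\varphi$ into cusp forms.

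\subsection{A sum of Green functions}

Let $\Lambda$ be the real multiple of $L$ whose determinant has absolute value $1$, and let $\Lambda'$ be its dual. For $x\in L\otimes\RR$ put
\[ R(x,Z)=\frac{2|(x,Z)|^2}{(Z,\bar Z)},\qquad |x|_Z^2=2R(x,Z)-x^2 . \]
Here $R$ is the norm of the projection of $x$ to the positive plane of $Z$. The form $|\cdot|_Z^2$ is positive definite and $\Lambda$ has covolume $1$ for it. Let $E(t)=\int_1^\infty e^{-tu}\,du/u$. We define
\[ \xi(x,Z)=e^{\pi x^2}E\big(2\pi R(x,Z)\big),\qquad
   \varphi(Z)=-\sum_{0\neq x\in\Lambda}\xi(x,Z)-\sum_{0\neq x\in\Lambda'}\xi(x,Z). \]
The function $\varphi$ takes values in $[-\infty,0]$ and is invariant under $O(L)^+$.

The terms $\xi$ are Kudla's Green functions. Their Levi form is the Schwartz form of Kudla and Millson, and its behaviour under the Fourier transform is well known \cite{K,KM}. We include the short computation. The point is that at the self-dual scale the theta series of $\Lambda$ and $\Lambda'$ cancel. One may think of $e^\varphi$ as the squared norm of a Borcherds product \cite{Bo} of weight $2$ in which a vector $x$ of negative norm has the exponent $e^{\pi x^2}$.

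We call a point of $\HH$ \emph{generic} if it is orthogonal to no nonzero vector of $L$.

\begin{prop}\label{psh}
We have $\ddb\varphi\geq-2\omega$. For every $k>0$ and every generic point $Z_0$ the function $e^{-k\varphi}$ is integrable on a neighbourhood of $Z_0$.
\end{prop}
\begin{proof}
We begin with the second statement. Since $E(t)\leq e^{-t}\log(1+1/t)$, on a small ball around $Z_0$ we have
\[ \xi(x,Z)\leq\epsilon_x\log\big(1+1/(2\pi R(x,Z))\big) \]
with constants $\epsilon_x$ of Gaussian decay. In tube coordinates the $(x,Z)$ are polynomials of degree at most $2$ whose coefficient vectors stay away from $0$. So the functions $(1+1/(2\pi R))^{1/4}$ have uniformly bounded integrals over the ball. We set aside finitely many $x$ so that the others satisfy $k\sum\epsilon_x\leq1/4$. By H\"older's inequality the product of their factors $e^{k\xi}$ is integrable. The finitely many remaining factors are bounded near $Z_0$ because $Z_0$ is generic. In particular $\varphi$ is not identically $-\infty$.

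To compute the Levi form we normalize $(Z,\bar Z)=2$. A unit tangent vector at $Z$ is given by a vector $W=W_1+iW_2$ orthogonal to $Z$ and $\bar Z$ with $|W_1|_Z^2+|W_2|_Z^2=2$. Where $(x,Z)\neq0$ we have $\ddb\log R=\omega$, and the derivative of $\log R$ along $W$ is $(x,W)/(x,Z)$. The first two derivatives of $-E(2\pi R)$ with respect to $\log R$ are $e^{-2\pi R}$ and $-2\pi Re^{-2\pi R}$. So the Levi form of $-\xi(x,\cdot)$ on $W$ is
\[ g(x)=\big(1-2\pi(x,W_1)^2-2\pi(x,W_2)^2\big)e^{-\pi|x|_Z^2}. \]
Along $(x,Z)=0$ the function $-\xi$ is the sum of $e^{\pi x^2}\log|(x,Z)|^2$ and a smooth function. This divisor therefore only adds a positive current.

In one variable $(1-4\pi u^2)e^{-\pi u^2}$ has Fourier eigenvalue $-1$, and so $\hat g=-g$. The Euclidean dual of $\Lambda$ is obtained from $\Lambda'$ by changing the sign of the components orthogonal to $Z$ and $\bar Z$. This does not change $g$. Poisson summation gives
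\[ \sum_{x\in\Lambda}g(x)+\sum_{x\in\Lambda'}g(x)=0 . \]
Since $g(0)=1$, the terms with $x\neq0$ add up to $-2$. The convergence is locally uniform. Thus on a relatively compact set and for any $\delta>0$, all large partial sums of $\varphi$ have Levi form at least $-(2+\delta)\omega$. They decrease to $\varphi$, which gives the first statement.
\end{proof}

\subsection{Decay at the cusps}

Let $T\in O(L)^+$ be a translation. In type II let $K$ be the lattice $(\Lambda\cap J^\perp)/(\Lambda\cap J)$ with the positive definite form $-x^2$. It has rank $n-2$ and its dual is $K'=(\Lambda'\cap J^\perp)/(\Lambda'\cap J)$. We put
\[ \beta(T)=\begin{cases}\sqrt{m(T)\,\theta(K)\,\theta(K')}&\text{in type II,}\\
                         \sqrt{2m(T)}&\text{in type III.}\end{cases} \]
This number is invariant under conjugation in $O(L)^+$, and $\beta(T^j)=j\beta(T)$.

\begin{prop}\label{decay}
For $s\to\infty$ we have
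\[ \varphi(z+isv)\leq-\big(2\beta(T)-o(1)\big)s , \]
uniformly for $z$ in compact subsets of the tube.
\end{prop}
\begin{proof}
All terms of $\varphi$ have the same sign, so we may keep only some of them.

In type III we keep the multiples of $e$. Write $\Lambda\cap\RR e=\ZZ ae$ and $\Lambda'\cap\RR e=\ZZ a'e$ with $a,a'>0$. Then $(\Lambda,e)=\ZZ/a'$, so $m(T)=v^2/(aa')$. At $z+isv$ we have $R(e,Z)=1/(y+sv)^2$. Since $\int_\RR E(2\pi u^2)\,du=\sqrt2$, comparison with a Riemann sum gives
\[ \sum_{j\neq0}\xi(jae,Z)\sim\frac{\sqrt{2v^2}}{a}\,s . \]
The same holds for $a'$. Finally $\sqrt{2v^2}\,(1/a+1/a')\geq2\sqrt{2m(T)}$.

In type II we keep the vectors in $J^\perp$. We measure areas in $J$ so that $e$ and $v$ span a parallelogram of area $1$. Let $a$ and $a'$ be the covolumes of $\Lambda\cap J$ and $\Lambda'\cap J$. The image of $\Lambda$ under $x\mapsto((x,e),(x,v))$ is dual to $\Lambda'\cap J$ and has covolume $1/a'$. Since $(T-1)x=(x,e)v-(x,v)e$ we get $m(T)=1/(aa')$.

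For $x\in J^\perp$ the number $(x,Z)$ does not depend on $s$, while $(Z,\bar Z)\sim4s(y,v)$. Let $x$ run over a coset of $\Lambda\cap J$ in $\Lambda\cap J^\perp$. Then $x^2$ is constant, and $(x,Z)$ runs over a translate of a lattice of covolume $a(y,v)$ in $\CC$. The integral of $E(\kappa|u|^2)$ over $\CC$ is $\pi/\kappa$. So the nonzero vectors of the coset contribute
\[ e^{\pi x^2}\sum E\Big(\frac{4\pi|(x,Z)|^2}{(Z,\bar Z)}\Big)
   \sim e^{\pi x^2}\,\frac{(Z,\bar Z)}{4a(y,v)}\sim\frac{e^{\pi x^2}}a\,s . \]
We apply this to an arbitrarily large finite set of cosets, and we do the same for $\Lambda'$. This gives
\[ \liminf_{s\to\infty}\frac{-\varphi(z+isv)}s\geq\frac{\theta(K)}a+\frac{\theta(K')}{a'}\geq2\beta(T). \]
All the Riemann sums converge uniformly for $z$ in a compact set.
\end{proof}

\subsection{Cusp forms}

We use H\"ormander's theorem in the following form \cite{D}. Let $X$ be a quasi-projective manifold of dimension $n$ with a K\"ahler metric $\omega$. Suppose that a line bundle on $X$ has a singular hermitian metric of curvature at least $\omega$. Then every $\bar\partial$-closed $(n,1)$-form with values in this bundle and finite $L^2$-norm is $\bar\partial u$ for some $u$ of finite $L^2$-norm.

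\begin{thm}\label{forms}
Let $L$ be a lattice of signature $(2,n)$, let $Z_0$ be generic and let $\varepsilon>0$. There is a cusp form $F$ for $O(L)^+$ of some weight $w>0$ such that $F(Z_0)\neq0$ and
\[ \ord_TF\geq(1-\varepsilon)\,\frac{\beta(T)}{4\pi}\,w \]
for all translations $T\in O(L)^+$.
\end{thm}
\begin{proof}
Let $\Gamma$ be a neat normal subgroup of finite index in $O(L)^+$ and put $X=\Gamma\backslash\HH$. The orbit of $Z_0$ gives finitely many points $p_i$ of $X$. Choose a compactly supported function $\psi\leq0$ on $X$ which is smooth away from the $p_i$ and equals $n\log|z-p_i|^2$ in coordinates near $p_i$. Then $\ddb\psi\geq-A\omega$ for some integer $A\geq0$.

Let $k$ be a positive integer and $w_k=2k+n+A+1$. We multiply the metric on the bundle of weight $w_k-n$ by $e^{-k\varphi-\psi}$. By Proposition \ref{psh} its curvature is then at least $\omega$. Let $G_0$ be a smooth section of weight $w_k$ which is holomorphic and nonzero near each $p_i$, and whose support is so small that $e^{-k\varphi}$ is integrable on it. We solve $\bar\partial u=\bar\partial G_0$ with $u$ of finite norm. The pole of $e^{-\psi}$ forces $u(p_i)=0$. So $G=G_0-u$ is holomorphic, it does not vanish at the $p_i$, and
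\begin{equation}\label{L2}
\int_X\|G\|^2e^{-k\varphi}\,\omega^n<\infty .
\end{equation}

We claim that $\ord_TG\geq k\beta(T)/2\pi$. Replacing $T$ by a power we may assume $T\in\Gamma$. Consider the points $z+\zeta v$, where $z$ lies in a small polydisc transversal to $v$, $0\leq\operatorname{Re}\zeta\leq1$ and $s=\operatorname{Im}\zeta\geq0$. They lie in a Siegel set, so they map to $X$ with bounded multiplicity. On this set $(Z,\bar Z)^{w_k}\omega^n$ is at least a constant times Lebesgue measure, because $w_k\geq n$. Write $G(z+\zeta v)=\sum_jG_j(z)e^{2\pi ij\zeta}$. By (\ref{L2}), Proposition \ref{decay} and Parseval's formula,
\[ \int|G_j(z)|^2\,dz\int_0^\infty e^{-4\pi js}\,e^{k(2\beta(T)-\delta)s}\,ds<\infty \]
for every $\delta>0$ and every $j$ with $G_j\neq0$. This proves the claim. In particular $G$ is a cusp form.

The translates of $G$ under $O(L)^+/\Gamma$ satisfy the same bounds and do not vanish at $Z_0$. Let $F$ be their product. Since $k/w_k\to1/2$, it has the required orders for large $k$.
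\end{proof}

We always have $\beta(T)\geq1$. For $n\geq9$ Lemma \ref{theta} gives $\beta(T)>1.4$, and $4\pi/1.4=8.975\ldots$ So we obtain

\begin{cor}\label{slope}
For every $\varepsilon>0$ there is a cusp form for $O(L)^+$ of slope at most $4\pi+\varepsilon$. If $n\geq9$ there is one of slope at most $8.98$. In both cases it can be chosen nonzero at a given generic point.
\end{cor}

For $L=II_{1,1}\oplus II_{1,1}$ the domain is a product of two upper half planes, and every cusp form has slope at least $12$ by the valence formula. So $4\pi=12.56\ldots$ cannot be replaced by a number below $12$.

\section{Varieties of general type}

The cusp forms of the previous section are applied first to the modular varieties themselves and then to the bases of period maps.

\subsection{Groups without reflections}

We say that $\Gamma$ has \emph{no reflections} if it contains no element $\pm\sigma$, where $\sigma$ is the reflection in a vector of negative norm.

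Let $n\geq9$ and $-1\in\Gamma$. By \cite[section 2]{GHS} and the appendix of \cite{Ma}, the variety $\Gamma\backslash\HH$ has a toroidal compactification with canonical singularities and no branch divisor in the boundary, and all branch divisors in the interior come from the elements $\pm\sigma$. Suppose that $\Gamma$ has no reflections and that $k$ is even. Then a form of weight $nk$ with $\ord_T\geq k$ for all translations $T\in\Gamma$ defines a $k$-canonical form on a smooth projective model.

\begin{thm}\label{free}
Let $L$ be a lattice of signature $(2,n)$ with $n\geq9$, and let $\Gamma\subset O(L)^+$ be a subgroup of finite index with no reflections. Then $\Gamma\backslash\HH$ is of general type.
\end{thm}
\begin{proof}
We may add $-1$ to $\Gamma$. By Corollary \ref{slope} there are a form $F\neq0$ of weight $w$ and an integer $j$ with $nj>w$ and $\ord_TF\geq j$ for all $T\in O(L)^+$. Let $k$ be even and let $G$ be any form of weight $k(nj-w)$ for $\Gamma$. Then $F^kG$ defines a $kj$-canonical form. For sufficiently divisible $k$ the space of such $G$ has dimension of order $k^n$.
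\end{proof}

For even $n$ the elements $\pm\sigma$ have determinant $-1$. This gives

\begin{cor}
If $n\geq10$ is even then $SO(L)^+\backslash\HH$ is of general type for every $L$.
\end{cor}

The next example shows that the bound on $n$ can be lowered by at most $2$.

\begin{prop}
For $L=II_{1,1}\oplus II_{1,1}\oplus D_4(-1)$ the $6$-dimensional variety $SO(L)^+\backslash\HH$ has Kodaira dimension $-\infty$.
\end{prop}
\begin{proof}
A nonzero $k$-canonical form gives a modular form $F$ of weight $6k$. Take $e$ primitive in the first copy of $II_{1,1}$. Then $F$ has order at least $k$ for each primitive isotropic $v$ in the closed cone of $II_{1,1}\oplus D_4(-1)$. Let $j\geq k$ be the least of these orders. The discriminant form is anisotropic and $D_4$ is alone in its genus, so a minimizing $v$ lies in a copy of $II_{1,1}$ with complement $D_4(-1)$. The first Fourier-Jacobi coefficient at $v$ is a nonzero Jacobi form
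\[ \phi(\tau,u)=\sum c(l,r)e^{2\pi i(l\tau+(r,u))} \]
of weight $6k$ and index $j$ for $D_4$.

Suppose $c(l,r)\neq0$ and put $Q(x)=l+(r,x)+j|x|^2/2$. For $x\in D_4$ this is the product of a Fourier exponent of $F$ with a primitive isotropic vector, so $Q(x)\geq j$. An arbitrary $x$ is a convex combination $\sum t_ix_i$ of the vertices of a Delaunay cell of $D_4$. The cell has radius $1$, and its centre $h$ has order $2$ modulo $D_4$. Hence
\[ Q(x)=\sum t_iQ(x_i)-\frac j2\big(1-|x-h|^2\big)>\frac j2 \]
whenever $x$ has odd order modulo $D_4$.

Choose $x_1,x_2$ of odd order such that $e^{\pi ij|x_1|^2\tau}\phi(\tau,x_1\tau+x_2)$ is not identically $0$. Multiply these functions over the $SL_2(\ZZ)$-orbit of $(x_1,x_2)$ modulo $D_4^2$. The result is a nonzero modular form with a character for $SL_2(\ZZ)$. Each factor has weight $6k$ and order greater than $j/2$ at infinity. The valence formula gives $6k>6j$, a contradiction.
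\end{proof}

\subsection{Period maps}\label{pm}

Let $M$ be a connected complex manifold of dimension $d\geq1$ and $B$ a normal crossing divisor. A \emph{period map} on $(M,B)$ is a holomorphic map from the universal cover of $M\setminus B$ to $\HH$ which is equivariant for a homomorphism $\pi_1(M\setminus B)\to O(L)^+$. This is the same as a polarized integral variation of Hodge structure of weight $2$ with $h^{2,0}=1$. We assume that it has \emph{maximal variation}, i.e.\ that it is an immersion at some point, and that the local monodromies around $B$ are unipotent. We make two preparations.

First we may assume that the image contains a generic point. Let $P$ be the lattice of vectors in $L$ orthogonal to the whole image. It is negative definite and invariant under the monodromy. We replace $L$ by $L_1=L\cap P^\perp$. By Baire's theorem some point of the image is generic for $L_1$. The new domain has dimension at least $d$. A unipotent monodromy $T$ is trivial on $P$, and $L_1'$ is the projection of $L'$. So the conditions $(T-1)L\subset NL$ and $(T-1)L'\subset NL$ pass to $L_1$.

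Second we recall the nilpotent orbit theorem \cite{S}. Let $q=0$ be the equation of $B$ near a smooth point and let $T$ be the local monodromy. If $T=1$ the period map extends holomorphically. Otherwise $T$ is a translation, and in its tube coordinates the period map is
\begin{equation}\label{orbit}
z=\frac{\log q}{2\pi i}\,v+z_0 .
\end{equation}
Here $z_0$ is holomorphic across $B$, and $z_0+isv$ lies in the tube for large $s$. Write $\lesssim$ for an inequality up to a constant and a power of $|\log|q||$. Let $\nu$ be the density of the pullback of $\omega^d$ in local coordinates. In (\ref{orbit}) the norm $y^2$ is bounded below, and only the derivative in $q$ has a pole. So a cusp form $F$ for $O(L)^+$ satisfies
\begin{equation}\label{local}
\|F\|\lesssim|q|^{\ord_TF},\qquad\nu\lesssim|q|^{-2}.
\end{equation}

The next lemma is a case of the negativity of kernels of Kodaira-Spencer maps (cf.\ \cite{Z}). We need the exact constant, so we give the proof.

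\begin{lem}\label{ricci}
On $M\setminus B$ we have $\ddb\log\nu\geq d\,\omega$. If the bilinear form vanishes on the span of the first derivatives of $Z$, then $\ddb\log\nu\geq(d+1)\omega$.
\end{lem}
\begin{proof}
Since $\nu$ is locally bounded, it is enough to treat points where the map is an immersion. Put $H(x_1,x_2)=(x_1,\bar x_2)$. Let $S$ be the holomorphic bundle spanned by $Z$ and its first derivatives, and let $G$ be the Gram determinant of these $d+1$ vectors for $H$. Up to a constant $\nu=|G|/H(Z,Z)^{d+1}$, so
\[ \ddb\log\nu=(d+1)\omega+\ddb\log|G| . \]

Choose a holomorphic frame $Z,W_1,\ldots,W_d$ of $S$ which at the given point is $H$-orthogonal with $H(Z,Z)=1$ and $H(W_i,W_i)=-1$. Denote by a dot the derivative along a tangent vector, and by $\operatorname{pr}$ the projection to the $H$-orthogonal complement of $S$. Since $\dot Z\in S$, the curvature formula for a subbundle shows that $\ddb\log|G|$ takes the value
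\[ -\sum_iH(\operatorname{pr}\dot W_i,\operatorname{pr}\dot W_i) \]
on this vector. The complement of $S$ is the orthogonal sum of $\CC\bar Z$ and a negative definite space. The component of $\dot W_i$ along $\bar Z$ is $(\dot W_i,Z)=-(W_i,\dot Z)$. So the value is at least $-\sum|(W_i,\dot Z)|^2$. By Bessel's inequality in the definite space orthogonal to $Z$ and $\bar Z$, this is at least $-\omega(\dot Z)$. In the second case the sum is $0$.
\end{proof}

\begin{thm}\label{vhs}
Let $M$ be a projective manifold of dimension $d$. Suppose that $(M,B)$ carries a period map with maximal variation and unipotent local monodromies. Then $M$ is of general type in each of the following cases.
\begin{enumerate}
\item $d\geq9$.
\item The local monodromies are trivial on $L/NL$, and $Nd\geq13$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $Z_0$ be a generic point in the image. There are a number $0<a<d$ and a cusp form $F$ of weight $w$ with $F(Z_0)\neq0$, such that $a\ord_TF>w$ for all nontrivial local monodromies $T$. In the first case this follows from Corollary \ref{slope}, because $n\geq d\geq9$. In the second case $\beta(T)\geq N$ by Lemma \ref{index}, and we use Theorem \ref{forms} and $13>4\pi$.

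Consider the volume form with local densities $\rho=\|F\|^{2a/w}\nu$. It is not identically $0$. By (\ref{PL}) and Lemma \ref{ricci},
\[ \ddb\log\rho\geq(d-a)\omega\qquad\text{on }M\setminus B . \]
By (\ref{local}), $\rho$ is bounded near the smooth points of $B$. So $\log\rho$ extends to a plurisubharmonic function across these points, and then across the remaining set of codimension at least $2$. We obtain a singular metric on the canonical bundle of $M$ whose curvature is a positive current and dominates a K\"ahler form on an open set. A line bundle with such a metric is big \cite{Bou}.
\end{proof}

The theorem applies to polarized families of K3 surfaces and of hyperk\"ahler manifolds. The number $13$ cannot be replaced by $12$, as the square of the elliptic modular curve $X(6)$ shows.

Local monodromies are always quasi-unipotent \cite{S}, so in a neat group they are unipotent. Applying the theorem to a resolution we get

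\begin{cor}
If $\Gamma$ is neat, then every subvariety of $\Gamma\backslash\HH$ of dimension at least $9$ is of general type.
\end{cor}

\section{Level structures and hyperbolicity}

Theorem \ref{vhs} covers surfaces from level $7$ on, but curves only from level $13$ on. We close this gap with the quadratic differential $(dZ,dZ)$, which has at most a simple pole at a cusp of type II. This differential also appears in the Arakelov inequalities for K3 surfaces \cite{STZ}. The idea of multiplying a metric by the norm of a cusp form goes back to Nadel \cite{N}.

\subsection{Entire curves}

Let $L$ be an even lattice of signature $(2,n)$. The group of level $N$ is
\[ \Gamma_L(N)=\{g\in O(L)^+\mid(g-1)L'\subset NL\}. \]
For unimodular $L$ it is the principal congruence subgroup. For polarized K3 surfaces it is the group acting trivially on the second cohomology modulo $N$. It is neat for $N\geq3$. Let $X_L(N)$ be the Baily-Borel compactification of $\Gamma_L(N)\backslash\HH$.

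We use the Ahlfors-Schwarz lemma in the following form \cite{Ko}. There is no continuous function $h\geq0$ on $\CC$, other than $0$, such that $\log h$ is subharmonic and $\ddb\log h\geq\delta h$ for some $\delta>0$.

\begin{prop}\label{entire}
For $N\geq7$ every nonconstant holomorphic map $\CC\to X_L(N)$ has its image in the boundary.
\end{prop}
\begin{proof}
Suppose not. Then the preimage $B$ of the boundary is discrete, and we get a nonconstant period map on $(\CC,B)$ with unipotent local monodromies. We make the reduction of section \ref{pm}. Let $F$ be the form of Theorem \ref{forms} for a generic point of the image and $\varepsilon=1/100$, scaled so that $\|F\|\leq1$. By Lemma \ref{index} a nontrivial local monodromy has $\beta(T)\geq7$ in type II and $\beta(T)\geq14$ in type III. Since $0.99\cdot7/2\pi>1.1$, we have
\begin{equation}\label{orders}
\|F\|^{2/w}\lesssim|q|^{1.1}\ \text{ in type II},\qquad\|F\|^{2/w}\lesssim|q|^{2.2}\ \text{ in type III}.
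\end{equation}
We identify the pullback of $\omega$ with its density $\nu$, and denote the derivative on $\CC$ by a dot.

Suppose first that $(\dot Z,\dot Z)$ is not identically $0$. The function
\[ \nu_1=|(\dot Z,\dot Z)|/(Z,\bar Z) \]
does not depend on the scaling of $Z$ and is single valued on $\CC\setminus B$. It satisfies $\ddb\log\nu_1\geq\nu$, and $\nu_1\leq\nu$ by the Cauchy-Schwarz inequality. In tube coordinates $(\dot Z,\dot Z)=(\dot z,\dot z)$. So (\ref{orbit}) gives $\nu_1\lesssim|q|^{-2}$ in type III. In type II we have $v^2=0$ and therefore $\nu_1\lesssim|q|^{-1}$. Put $h=\|F\|^{2a/w}\nu_1$ with $a=0.95$. Then
\[ \ddb\log h\geq(1-a)\nu\geq(1-a)h\qquad\text{on }\CC\setminus B . \]

Suppose next that $(\dot Z,\dot Z)$ vanishes identically. Put $h=\|F\|^{2a/w}\nu$ with $a=1.9$. The second part of Lemma \ref{ricci} gives
\[ \ddb\log h\geq(2-a)\nu\geq(2-a)h\qquad\text{on }\CC\setminus B . \]

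In both cases (\ref{local}) and (\ref{orders}) show that $h$ tends to $0$ at each point of $B$ with nontrivial monodromy. At any other point the period map extends. So $h$ is continuous on $\CC$, its logarithm is subharmonic, and the differential inequality holds on all of $\CC$. Since $h$ is not identically $0$, this contradicts the Ahlfors-Schwarz lemma.
\end{proof}

\subsection{The optimal level}

\begin{thm}\label{level}
Let $L$ be an even lattice of signature $(2,n)$ and let $N\geq7$. Then $X_L(N)$ is Kobayashi hyperbolic and all its subvarieties are of general type. If $L$ contains $II_{1,1}\oplus II_{1,1}$, then both statements are false for every $N\leq6$.
\end{thm}
\begin{proof}
The boundary of $X_L(N)$ consists of points and of curves attached to isotropic planes $J$. The stabilizer of $J$ acts trivially on $L\cap J$ modulo $N$. So the normalization of each boundary curve covers the modular curve $X(N)$, which has genus at least $3$ for $N\geq7$. Together with Proposition \ref{entire} this shows that every holomorphic map $\CC\to X_L(N)$ is constant. By Brody's theorem \cite{Ko} the compact complex space $X_L(N)$ is Kobayashi hyperbolic. In particular all curves in it have geometric genus at least $2$.

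A subvariety of dimension $d\geq2$ is not contained in the boundary. A suitable resolution of it carries a period map with maximal variation whose local monodromies are unipotent and lie in $\Gamma_L(N)$. Since $Nd\geq14$, it is of general type by Theorem \ref{vhs}.

Now suppose that $L$ contains $II_{1,1}\oplus II_{1,1}$. We identify this summand with the integral $2\times2$ matrices. Let two copies of the principal congruence subgroup $\Gamma(N)\subset SL_2(\ZZ)$ act on it from the left and from the right, and trivially on its complement. These isometries lie in $\Gamma_L(N)$. Fixing one of the two variables we obtain a nonconstant map $X(N)\to X_L(N)$. For $N\leq6$ the curve $X(N)$ has genus at most $1$.
\end{proof}

The same proof works for the larger group acting trivially on $L/NL$, with $L$ not necessarily even, if $N\geq9$. The only change is in type III, where Lemma \ref{index} gives $\beta(T)\geq9\sqrt2>4\pi$. This is enough if $\varepsilon$ is taken close to $0$ and, in the first case of Proposition \ref{entire}, $a$ is taken close to $1$.

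\end{document}
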